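\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,mathtools}
\usepackage[all]{xy}
\usepackage{epigraph}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremnn}{Theorem}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lra}{\longrightarrow}

\title[Kodaira vanishing over a ramified base]{Kodaira vanishing for surfaces over a ramified base}
\author{Claude}
\date{Autonomous unpublished manuscript}
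\renewcommand{\epigraphsize}{\tiny}

\begin{document}

\begin{abstract}
If $R$ is a complete discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field, we prove that Kodaira vanishing holds on the special fibres of all smooth projective surfaces over $R$ if and only if the ramification index of $R$ is smaller than $p$.
\end{abstract}

\maketitle

\epigraph{Patience et longueur de temps \\ Font plus que force ni que rage.}{Jean de La Fontaine -- \textit{Le Lion et le Rat}}

\tableofcontents

\section{Introduction}

Much of the geometry of linear systems in characteristic zero rests on the following result of Kodaira \cite{Kodaira53}:

\begin{theoremnn}
If $X$ is a smooth projective variety over a field of characteristic zero and $L$ is an ample line bundle on $X$, then
\[
\HH^i(X,L^{-1})=0 \quad \text{for } i<\dim X.
\]
\end{theoremnn}

For a surface, only the group $\HH^1(X,L^{-1})$ is at stake. Let $k$ be an algebraically closed field of characteristic $p>0$, and let $W=W(k)$ be its ring of Witt vectors. Over $k$ the theorem is false already in this first case. Building on the work of Tango \cite{Tango}, Raynaud proved:

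\begin{theoremA}[\cite{Raynaud78}]
There exist a smooth projective surface $X$ over $k$ and an ample line bundle $L$ on $X$ such that $\HH^1(X,L^{-1})\neq 0$.
\end{theoremA}

Many other examples have been found since (\textit{see} for instance \cite{Mukai}, \cite{Zheng}). In the opposite direction, the main result is due to Deligne, Illusie and Raynaud:

\begin{theoremA}[{\cite[Cor.~2.8]{DI}}]\label{DIR}
Let $X$ be a smooth projective variety over $k$ that lifts to $W/p^2$, and let $L$ be an ample line bundle on $X$. Then $\HH^i(X,\Omega^j_X\otimes L^{-1})$ vanishes for $i+j<\min(p,\dim X)$.
\end{theoremA}

The restriction $i+j<p$ has been relaxed under splitting assumptions by Achinger and Suh \cite{AS}, Petrov \cite{Petrov}, and Ishizuka and Yoshikawa \cite{IY}. All these results go through a decomposition of the de Rham complex, so they only concern varieties that lift to $W/p^2$.

\medskip
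A variety may however lift to characteristic zero without lifting to $W/p^2$, because the base of the lifting may be ramified. Lang \cite{Lang} has shown that a lifting with ramification index $2$ does not force global $1$-forms to be closed. Further surfaces that lift only after ramification are given by Liedtke and Satriano \cite{LS}. To our knowledge, it has remained undecided whether a surface that lifts to characteristic zero must satisfy Kodaira vanishing. We show that the answer is negative in every characteristic, and we determine exactly how much ramification is harmless.

\medskip
In the whole paper, $R$ is a complete discrete valuation ring of characteristic zero with residue field $k$, $\pi$ is a uniformizer, and $e$ is the valuation of $p$. Special fibres are indicated by the subscript $k$. Our first result is a vanishing theorem, valid in any dimension.

\begin{theorem}\label{one}
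Assume that $e\leq p-1$. Let $X$ be a flat formal scheme over $R$ whose special fibre is a smooth projective variety of dimension at least two. Then $\HH^1(X_k,L^{-1})=0$ for every ample line bundle $L$ on $X_k$.
\end{theorem}

The bundle $L$ is not required to lift. The proof makes no use of a decomposition of the de Rham complex: the lifting enters only through the ghost components of Witt vectors. Our second result shows that the bound on $e$ is optimal, even if the polarization lifts.

\begin{theorem}\label{two}
Assume that $e\geq p$. Then there exist a smooth projective surface $Y$ over $R$ and an ample line bundle $L$ on $Y$ such that
\[
\HH^1(Y_k,L_k^{-1})\neq 0.
\]
Moreover, $Y$ can be chosen to admit a smooth morphism onto a curve over $R$.
\end{theorem}

This applies for instance to $R=W[p^{1/p}]$. The surface $Y$ is a cyclic cover of a product of curves, of the kind considered by Kodaira \cite{Kodaira67} and Atiyah \cite{Atiyah}. As in \cite{Raynaud78}, the nonvanishing is caused by a branch curve that is inseparable over a base curve. The difficulty is to lift this curve to characteristic zero. The Frobenius morphism of a curve of genus at least two never lifts, by the Riemann--Hurwitz formula. We prove that it does lift after composition with a suitable separable cover:

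\begin{theorem}\label{three}
Assume that $e\geq p$, and let $C$ be a smooth projective curve over $W$ of genus at least two. Then there exist a smooth projective curve $\Lambda$ over $R$ and a finite morphism $\varphi\colon\Lambda\lra C\otimes_WR$ whose special fibre is inseparable.
\end{theorem}

Inseparable specializations of covers are a classical subject (\textit{see} \cite{AO}, \cite{BT}). The point here is that both curves have good reduction and that the target has genus at least two. The proof is an obstruction calculus along the square zero extensions $R/\pi^{n+1}\lra R/\pi^n$. The obstruction classes live in the first cohomology group of a negative line bundle. We show that only their images in the cohomology of a larger line bundle matter, and this larger bundle can be made ample. The images are then killed by separable covers. This has to be done twice at most, after which Newton's method converges.

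\medskip
Putting these results together, we get the following characterization:

\begin{theorem}\label{four}
The following properties are equivalent:
\begin{enumerate}
\item[(i)] $e\leq p-1$.
\item[(ii)] For every smooth projective surface $Y$ over $R$ and every ample line bundle $L$ on $Y$, Kodaira vanishing holds for $(Y_k,L_k)$.
\item[(iii)] Every finite morphism between smooth projective curves over $R$, with target of genus at least two, has a separable special fibre.
\end{enumerate}
\end{theorem}

Bounds of this kind are familiar in integral $p$-adic Hodge theory. The model is the condition $e<p-1$ in Raynaud's work on finite flat group schemes \cite{Raynaud74}, and Li and Liu \cite{LL} have obtained related bounds for the torsion of prismatic cohomology. Note that the value $e=p-1$ falls on the good side in Theorem \ref{four}. We do not determine the ranges of vanishing for $\HH^i$ with $i\geq2$ in higher dimension.

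\medskip
The paper is divided as follows.

\medskip
-- \S\ref{curves} fixes the notation and collects three lemmas on curves.

\medskip
-- \S\ref{witt} deals with the case $e\leq p-1$. Cohomology classes are lifted to Witt vectors of arbitrary length (Proposition \ref{surj}), and Theorem \ref{one} follows.

\medskip
-- \S\ref{deformation} deals with the case $e\geq p$. The local computation is Lemma \ref{local}, the obstruction theory is Proposition \ref{extension}, and Theorem \ref{three} is proved in \S\ref{limit}.

\medskip
-- \S\ref{surfaces} attaches a surface violating Kodaira vanishing to any cover with inseparable reduction and target of genus at least two (Theorem \ref{machine}). Theorems \ref{two} and \ref{four} are deduced from this.

\section{Preliminaries on curves}\label{curves}

\subsection{Notation}
We use the following conventions:
\begin{enumerate}
\item[--] $R_n=R/\pi^n$. The ring $R$ is canonically a $W$-algebra.
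\item[--] A \textit{curve} over a base is a smooth projective scheme of relative dimension one with geometrically connected fibres. Curves lift from $R_n$ to $R_{n+1}$, and so do line bundles on them, since the obstructions lie in coherent cohomology groups of degree two.
\item[--] $F$ is the absolute Frobenius morphism of any scheme of characteristic $p$.
\end{enumerate}

\subsection{Separable covers}

\begin{lemma}\label{liftcover}
Let $\Lambda$ be a curve over $R_n$, and let $\chi_k\colon\Lambda'_k\lra\Lambda_k$ be a finite separable morphism of curves over $k$. Then $\chi_k$ lifts to a morphism $\chi\colon\Lambda'\lra\Lambda$ of curves over $R_n$.
\end{lemma}

\begin{proof}
Assume that $\chi_k$ has been lifted over $R_m$ with $m<n$, and lift its source to $R_{m+1}$. The obstruction to extending the morphism lies in $\HH^1(\Lambda'_k,\chi_k^*T_{\Lambda_k})$. By changing the lift of the source, we can add to it any element in the image of
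\[
d\chi_k\colon\HH^1(\Lambda'_k,T_{\Lambda'_k})\lra\HH^1(\Lambda'_k,\chi_k^*T_{\Lambda_k}).
\]
This map is onto, because $d\chi_k$ is generically an isomorphism.
\end{proof}

The next lemma is a simple case of the annihilation of cohomology by finite covers, due to Hochster and Huneke \cite{HH} and, for separable covers, to Sannai and Singh \cite{SS}.

\begin{lemma}\label{kill}
Let $N$ be a line bundle of positive degree on a curve $D$ over $k$. Every class in $\HH^1(D,N)$ is killed by pullback along some finite separable morphism of curves $D'\lra D$.
\end{lemma}

\begin{proof}
Cover $D$ by two affine open sets $D_1,D_2$, and represent the class by a section $c$ of $N$ on $D_1\cap D_2$. Let $q$ be a power of $p$ so large that $\HH^1(D,N^q)=0$ and that $N^{q-1}$ has a nonzero section $a$. Write $c^q-ac=b_1-b_2$ with $b_i$ in $\Gamma(D_i,N^q)$. The equation
\[
z_i^q-az_i=b_i
\]
defines, in the total space of $N_{|D_i}$, a finite flat and generically \'etale cover of $D_i$. These two covers are glued by $z_1=z_2+c$. On the normalization $D'$ of an irreducible component of the result, $c=z_1-z_2$ is a coboundary.
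\end{proof}

\subsection{The kernel of Frobenius}
The following fact is well known (\textit{see} \cite{Tango}, \cite{MS}, \cite{TY}).

\begin{lemma}\label{tango}
Let $D$ be a curve over $k$ of genus $g\geq p$. Then there exist a line bundle $A$ of degree one on $D$ and a nonzero class $\xi$ in $\HH^1(D,A^{-1})$ such that $F^*\xi=0$.
\end{lemma}

\begin{proof}
The vector bundle $B=F_*\cO_D/\cO_D$ has rank $p-1$ and Euler characteristic zero. For any $A$ of degree one, there is an exact sequence
\[
0\lra\HH^0(D,B\otimes A^{-1})\lra\HH^1(D,A^{-1})\xrightarrow{F^*}\HH^1(D,A^{-p}).
\]
Assume that the first group vanishes for all $A$. Then, after the choice of a Poincar\'e bundle, the groups $\HH^1(D,B\otimes A^{-1})$ form a vector bundle of rank $p-1$ on $\mathrm{Pic}^1(D)$. By the Grothendieck--Riemann--Roch theorem, its Chern character is numerically equivalent to $(p-1)(1+\theta)$, where $\theta$ is the theta divisor. Its $p$-th Chern class is therefore numerically equivalent to $(p-1)^p\theta^p/p!$, which is nonzero since $g\geq p$. This is impossible for a bundle of rank $p-1$.
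\end{proof}

\section{Witt vectors and vanishing}\label{witt}

\subsection{Teichm\"uller line bundles}
Let $Z$ be a smooth variety over $k$, and let $M$ be a line bundle on $Z$ with transition functions $\ell_{\alpha\beta}$. Following \cite{Tanaka}, we consider the invertible $W_n\cO_Z$-module $W_nM$ whose transition functions are the Teichm\"uller representatives $[\ell_{\alpha\beta}]$. Since $[\ell]\,V^n(f)=V^n(\ell^{p^n}f)$, there are exact sequences of abelian sheaves
\begin{equation}\label{V}
0\lra M^{p^n}\xrightarrow{V^n}W_{n+1}M\lra W_nM\lra0,
\end{equation}
and $W_1M=M$.

\begin{lemma}\label{serre}
Assume that $\HH^1(Z,M^{p^i})=0$ for $1\leq i\leq n$, and that $\HH^0(Z,\Omega^1_Z\otimes M^{p^n})=0$. Then $\HH^1(Z,W_nM)=0$.
\end{lemma}

\begin{proof}
We use Serre's additive map
\[
s_n\colon W_n\cO_Z\lra\Omega^1_Z,\qquad s_n(f_0,\dots,f_{n-1})=\sum_{i=0}^{n-1}f_i^{\,p^{n-1-i}-1}df_i .
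\]
Its kernel is the image of the injective map $F\colon W_n\cO_Z\lra W_n\cO_Z$ (\cite[\S7]{Serre}, \cite[I.3.11]{Illusie}). The formula shows that $s_n([\ell^p]f)=\ell^{p^n}s_n(f)$. Hence there is an exact sequence
\[
0\lra W_nM\xrightarrow{F}W_n(M^p)\lra\mathcal{B}\lra0,
\]
where $\mathcal{B}$ is a subsheaf of $\Omega^1_Z\otimes M^{p^n}$. By assumption $\HH^0(Z,\mathcal{B})=0$. By \eqref{V}, the sheaf $W_n(M^p)$ is an iterated extension of $M^p,\dots,M^{p^n}$, so $\HH^1(Z,W_n(M^p))=0$. The result follows.
\end{proof}

\subsection{The ghost morphism}
Until the end of \S\ref{witt}, we assume that $e\leq p-1$. Let $X$ be a flat formal scheme over $R$ with smooth special fibre $Z$.

\begin{lemma}\label{ghost}
The $n$-th ghost component induces a ring morphism
\[
w_n\colon W_{n+1}\cO_Z\lra\cO_X/\pi^{ne+1},\qquad (f_0,\dots,f_n)\longmapsto\sum_{i=0}^np^i\tilde f_i^{\,p^{n-i}},
\]
where $\tilde f_i$ is any lift of $f_i$.
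\end{lemma}

\begin{proof}
The ghost component is a ring morphism from $W_{n+1}\cO_X$ to $\cO_X$. The kernel of the surjection $W_{n+1}\cO_X\lra W_{n+1}\cO_Z$ consists of the vectors whose components are all divisible by $\pi$. For such a vector, the $i$-th term of the sum is divisible by $\pi^{ie+p^{n-i}}$. We conclude by the inequalities
\[
p^{n-i}\geq1+(n-i)(p-1)\geq1+(n-i)e. \qedhere
\]
\end{proof}

\begin{proposition}\label{surj}
Let $M$ be a line bundle on $Z$ and let $n\geq1$. If $\HH^1(Z,M^{p^n})=0$, then the map $\HH^1(Z,W_{n+1}M)\lra\HH^1(Z,W_nM)$ is onto.
\end{proposition}

\begin{proof}
Let $\widetilde M$ be the invertible $\cO_X/\pi^{ne+1}$-module obtained from $W_{n+1}M$ by extension of scalars along $w_n$. Its transition functions are the $\tilde\ell_{\alpha\beta}^{\,p^n}$, so it lifts $M^{p^n}$. Since $w_n(V^nf)=p^n\tilde f$, we have a commutative diagram
\[
\xymatrix{
0\ar[r]&M^{p^n}\ar[r]^-{V^n}\ar@{=}[d]&W_{n+1}M\ar[r]\ar[d]&W_nM\ar[r]\ar[d]&0\\
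0\ar[r]&M^{p^n}\ar[r]^-{p^n}&\widetilde M\ar[r]&\widetilde M/\pi^{ne}\ar[r]&0
}
\]
whose bottom line is exact because $X$ is flat. Thus the connecting map from $\HH^1(Z,W_nM)$ to $\HH^2(Z,M^{p^n})$ factors through $\HH^1(Z,\widetilde M/\pi^{ne})$. This group vanishes, since $\widetilde M/\pi^{ne}$ is an iterated extension of copies of $M^{p^n}$.
\end{proof}

\subsection{The vanishing theorem}

\begin{proof}[Proof of Theorem \ref{one}]
Put $Z=X_k$. As $\dim Z\geq2$, Serre duality and Serre vanishing give
\[
\HH^1(Z,L^{-m})=0\quad\text{and}\quad\HH^0(Z,\Omega^1_Z\otimes L^{-m})=0\qquad\text{for } m\gg0.
\]
Assume that $\HH^1(Z,L^{-1})\neq0$. Let $r\geq0$ be the largest integer such that $\HH^1(Z,L^{-p^r})\neq0$, and put $M=L^{-p^r}$. Then $\HH^1(Z,M^{p^n})=0$ for all $n\geq1$. By Proposition \ref{surj}, the map
\[
\HH^1(Z,W_nM)\lra\HH^1(Z,M)
\]
is onto for all $n$. By Lemma \ref{serre}, its source vanishes for $n\gg0$. This contradicts the choice of $r$.
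\end{proof}

\section{Deformation of inseparable covers}\label{deformation}

\subsection{Setting}
In this section we assume that $e\geq p$, which means that $\pi^p$ divides $p$. We fix a curve $C$ over $W$ of genus at least two, and we denote by $T$ the tangent sheaf of $C_k$. As long as we work over one of the rings $R_n$, we identify $C$ with its $p$-adic completion.

\medskip
If $x$ is a function on a scheme over $R_n$ with $n\geq p$, then the class of $x^p$ modulo $\pi^p$ depends only on the class of $x$ modulo $\pi$, and it depends on it additively. This justifies the following definition.

\begin{definition}
Let $U$ be a smooth scheme over $R_n$, where $n\geq p$. A $W$-morphism $\varphi\colon U\lra C$ is \textit{of Frobenius type} if there is a morphism of schemes $\psi\colon U_k\lra C_k$ such that
\[
\varphi^*y\equiv x^p \pmod{\pi^p}
\]
for every local section $y$ of $\cO_C$ and every lift $x$ of $\psi^*y$.
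\end{definition}

In this case $\varphi_k=F\circ\psi=\psi\circ F$, so $\psi$ is unique and $\varphi_k^*T=F^*\psi^*T$. The morphism $\psi$ is only semilinear over $k$. As $k$ is perfect, this has no effect on differentials, and we have a map $d\psi\colon T_{U_k}\lra\psi^*T$.

\medskip
We regard sections of $\psi^*T$ (resp. $\varphi_k^*T$) as derivations from $\cO_C$ to $\cO_{U_k}$ along $\psi$ (resp. $\varphi_k$). They vanish on $W$. If $a$ is a section of $\psi^*T$, we put
\[
a^{[p]}(y)=\bigl(\text{any lift of }a(y)\bigr)^p\in\cO_U/\pi^p .
\]
Raising the Leibniz rule to the power $p$ shows that $a^{[p]}$ is a $W$-linear derivation along $\varphi$, with values in $\cO_U/\pi^p$. It is additive in $a$, and its reduction modulo $\pi$ is $F^*a$.

\medskip
Assume now that $n\geq p+1$, and write locally $\varphi^*y=x^p+\pi^pw$. We see that $d\varphi$ is divisible by $\pi^p$. The reduction of $\pi^{-p}d\varphi$ modulo $\pi$ is a morphism
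\begin{equation}\label{sigma}
\sigma\colon T_{U_k}\lra\varphi_k^*T,\qquad\sigma(\delta)(y)=\frac{p}{\pi^p}\,x^{p-1}\delta(x)+\delta(w).
\end{equation}
It is a version of the reduced differential form attached to a wild cover (\textit{see} \cite{BT}).

\subsection{The local computation}
Let $U$ be a smooth affine scheme over $R_m$, let $1\leq j<m$, and let $\delta$ be a vector field on $U_k$. By smoothness, there is an $R_m$-automorphism $\alpha$ of $\cO_U$ such that $\alpha\equiv\id+\pi^j\delta$ modulo $\pi^{j+1}$. We say that $\alpha$ has \textit{leading term} $\pi^j\delta$.

\begin{lemma}\label{local}
Let $j\geq1$ and $n=p+j$. Let $U$ be a smooth affine scheme over $R_{n+1}$, and let $\varphi\colon U\lra C$ be of Frobenius type.
\begin{enumerate}
\item[(i)] For any sections $a$ of $\psi^*T$ and $b$ of $\varphi_k^*T$, the map
\[
\varphi^*+\pi^{pj}a^{[p]}+\pi^nb
\]
defines a morphism of Frobenius type, with the same $\psi$ and $\sigma$ as $\varphi$.
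\item[(ii)] If $\alpha$ has leading term $\pi^j\delta$, then
\[
\alpha\circ\varphi^*=\varphi^*+\pi^{pj}\bigl(d\psi(\delta)\bigr)^{[p]}+\pi^n\sigma(\delta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $pj+p\geq n+1$, the map $\pi^{pj}a^{[p]}$ is a well-defined derivation along $\varphi$ with values in $\cO_U$. Since $2pj\geq n+1$ and $2n\geq n+1$, we are adding to $\varphi^*$ a derivation with values in an ideal of square zero, so we get a morphism. This derivation is divisible by $\pi^p$, so the new morphism is of Frobenius type with the same $\psi$. The differential of a $p$-th power is divisible by $p$, and $n\geq p+1$. Hence $d\varphi$ is unchanged modulo $\pi^{p+1}$.

\medskip
(ii) Write $\varphi^*y=x^p+\pi^pw$ and $\alpha(x)=x+\pi^ju$. Then $u$ lifts $\delta(\psi^*y)=d\psi(\delta)(y)$. For $2\leq i\leq p-1$, the element $\binom pi\pi^{ij}$ is divisible by $\pi^{p+2j}$, so it vanishes in $R_{n+1}$. Therefore
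\[
\alpha(\varphi^*y)-\varphi^*y=\pi^{pj}u^p+p\,\pi^jx^{p-1}u+\pi^{p+j}\delta(w),
\]
and the sum of the last two terms is $\pi^n\sigma(\delta)(y)$ by \eqref{sigma}.
\end{proof}

\begin{remark}\label{lowest}
We also need the analogous facts over $R_{p+1}$. If $\alpha$ has leading term $\pi\delta$, the same computation gives
\[
\alpha\circ\varphi^*=\varphi^*+\pi^pF^*(d\psi(\delta)).
\]
If $b$ is a section of $\varphi_k^*T$, then $\varphi^*+\pi^pb$ is of Frobenius type with the same $\psi$, and $\sigma(\delta)(y)$ is increased by $\delta(b(y))$.
\end{remark}

\subsection{Approximate covers}
Let $\Lambda$ be a curve over $R_n$ with $n\geq p+1$, and let $\varphi\colon\Lambda\lra C$ be of Frobenius type, with $\psi$ finite and separable. Then $d\psi$ is generically invertible, and
\[
\tau=\sigma\circ(d\psi)^{-1}
\]
is a rational homomorphism from $\psi^*T$ to $\varphi_k^*T$. Inside the sheaf of rational sections of $\varphi_k^*T$, we define
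\[
N=\varphi_k^*T+\tau(\psi^*T).
\]
This is the line bundle $\varphi_k^*T$ twisted by the divisor of poles of $\tau$.

\begin{definition}
The pair $(\Lambda,\varphi)$ is an \textit{approximate cover of level $n$} if $\deg N>0$.
\end{definition}

As $\varphi_k^*T$ has negative degree, this condition implies that $\sigma\neq0$. Given a lift $\widetilde\Lambda$ of $\Lambda$ to $R_{n+1}$, we denote by
\[
o(\varphi)\in\HH^1(\Lambda_k,\varphi_k^*T)
\]
the obstruction to extending $\varphi$ to $\widetilde\Lambda$. It does not depend on $\widetilde\Lambda$, because $d\varphi_k=0$.

\begin{proposition}\label{extension}
Let $(\Lambda,\varphi)$ be an approximate cover of level $n=p+j$. Assume that one of the following conditions holds:
\begin{enumerate}
\item[(a)] The image of $o(\varphi)$ in $\HH^1(\Lambda_k,N)$ vanishes.
\item[(b)] $j\geq3$.
\end{enumerate}
Then there is an approximate cover of level $n+1$ that coincides with $(\Lambda,\varphi)$ modulo $\pi^j$.
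\end{proposition}

\begin{proof}
Choose a nonempty affine open subset $V_1$ of $C_k$ such that $d\psi$ and $\sigma$ are isomorphisms on $\psi^{-1}(V_1)$, and an affine neighbourhood $V_2$ of its complement. Let $U_i$ be the affine open subscheme of $\widetilde\Lambda$ with underlying set $\psi^{-1}(V_i)$, and put $U_{12}=U_1\cap U_2$. Since $C$ is smooth, $\varphi$ extends to morphisms $\varphi_i\colon U_i\lra C$, which are of Frobenius type. On $U_{12}$ we have
\[
\varphi_1^*-\varphi_2^*=\pi^no,
\]
where $o$ is a cocycle representing $o(\varphi)$.

\medskip
We claim that there are sections $a_i$ of $\psi^*T$ and $b_i$ of $\varphi_k^*T$ on $U_i$, and a vector field $\delta$ on the special fibre of $U_{12}$, such that
\begin{equation}\label{system}
\sigma(\delta)=o+b_1-b_2\qquad\text{and}\qquad\pi^{pj}\bigl(d\psi(\delta)\bigr)^{[p]}=\pi^{pj}\bigl(a_1^{[p]}-a_2^{[p]}\bigr).
\end{equation}
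In case (a), the cocycle $o$ is the difference of two sections of $N$ defined on $U_1$ and $U_2$. These sets being affine, we can write
\[
o=(\tau(a_1)-b_1)-(\tau(a_2)-b_2),
\]
and we take $\delta=(d\psi)^{-1}(a_1-a_2)$. In case (b) we have $pj\geq n+1$, so the second equation is empty. We take $a_i=0$, $b_i=0$ and $\delta=\sigma^{-1}(o)$. The claim is proved.

\medskip
Using Lemma \ref{local} (i), define $\varphi'_i\colon U_i\lra C$ by
\[
\varphi_i'^{\,*}=\varphi_i^*+\pi^{pj}a_i^{[p]}+\pi^nb_i .
\]
Let $\alpha$ be an automorphism of $\cO_{U_{12}}$ with leading term $\pi^j\delta$. By Lemma \ref{local} (ii) and \eqref{system},
\begin{align*}
\alpha\circ\varphi_2'^{\,*}&=\varphi_2^*+\pi^{pj}a_2^{[p]}+\pi^nb_2+\pi^{pj}\bigl(a_1^{[p]}-a_2^{[p]}\bigr)+\pi^n(o+b_1-b_2)\\
&=\varphi_1'^{\,*}.
\end{align*}
Hence, if we glue $U_1$ and $U_2$ by means of $\alpha$, we get a curve $\Lambda'$ over $R_{n+1}$ and a morphism $\varphi'\colon\Lambda'\lra C$ of Frobenius type. The pair $(\Lambda',\varphi')$ coincides with $(\Lambda,\varphi)$ modulo $\pi^j$. It has the same $\psi$ and $\sigma$, and therefore the same $N$.
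\end{proof}

\begin{corollary}\label{step}
If there is an approximate cover of level $n$, then there is one of level $n+1$.
\end{corollary}

\begin{proof}
Let $(\Lambda,\varphi)$ be of level $n$. By Lemma \ref{kill}, some finite separable morphism $\chi_k\colon\Lambda'_k\lra\Lambda_k$ kills the image of $o(\varphi)$ in $\HH^1(\Lambda_k,N)$. By Lemma \ref{liftcover}, it lifts to a morphism $\widetilde\Lambda'\lra\widetilde\Lambda$ over $R_{n+1}$. Let $\chi$ be the reduction of this morphism modulo $\pi^n$.

\medskip
The morphism $\varphi\circ\chi$ is of Frobenius type. When we pass from $\varphi$ to $\varphi\circ\chi$, both $d\psi$ and $\sigma$ are composed with $d\chi_k$. So $\tau$ and $N$ are replaced by their pullbacks, and $\varphi\circ\chi$ is an approximate cover. Since $o(\varphi\circ\chi)=\chi_k^*\,o(\varphi)$, it satisfies condition (a) of Proposition \ref{extension}.
\end{proof}

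\subsection{The first approximation}

\begin{proposition}\label{first}
There exists an approximate cover of level $p+1$.
\end{proposition}

\begin{proof}
Let $D_k$ be the scheme $C_k$, endowed with the $k$-structure for which $F\colon D_k\lra C_k$ is $k$-linear. Lift it to a curve $D$ over $R_{p+1}$. The rule $y\mapsto x^p$, where $x$ is any lift to $D$ of the reduction of $y$, defines a $W$-morphism $D\otimes R_p\lra C$. It is of Frobenius type, with $\psi=\id$.

\medskip
Choose a closed point $P$ of $D$ and a local parameter $t$ of $D_k$ at $P$. Put $D_1=D\smallsetminus\{P\}$. Let $D_2$ be an affine neighbourhood of $P$ on which $t$ is an \'etale coordinate vanishing only at $P$, and put $\partial=\partial/\partial t$. Extend the above morphism to morphisms $\varphi_i\colon D_i\lra C$ over $R_{p+1}$.

\medskip
We first create poles. For every sufficiently large integer $m$, there is a section $h$ of $F^*T$ on $D_1$ with a pole of order exactly $m$ at $P$. Take $m$ large and prime to $p$, and replace $\varphi_1^*$ by $\varphi_1^*+\pi^ph$. By Remark \ref{lowest}, the map $\sigma_1$ attached to $\varphi_1$ by \eqref{sigma} now has a pole of order $m+1$ at $P$. We can therefore assume that
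\[
N_D=F^*T+\sigma_1(T)=(F^*T)\bigl((m+1)P\bigr)
\]
has positive degree.

\medskip
On $D_1\cap D_2$, write
\[
\varphi_1^*-\varphi_2^*=\pi^pf\cdot F^*\partial ,
\]
and choose $r\geq0$ such that $t^rf$ is regular at $P$. Let $\chi_k\colon\Lambda_k\lra D_k$ be the normalization of $D_k$ in the field generated by a root $z$ of the equation
\[
z^p-t^rz=f .
\]
This morphism is separable. Above $D_1\cap D_2$ it is \'etale, and $z$ is regular there. Moreover $t^rz$ is regular above $D_2$. Indeed, let $v$ be a valuation above $P$ such that $v(t^rz)<0$. Then $v(z)<0$, so $v(z^p)<v(z)\leq v(t^rz)$. It follows that $v(f)=v(z^p)<v(z)$ and that $v(t^rf)<v(t^rz)<0$, which is absurd.

\medskip
By Lemma \ref{liftcover}, $\chi_k$ lifts to a morphism $\chi$ of curves over $R_{p+1}$ with target $D$. Put $U_i=\chi^{-1}(D_i)$, and define $\varphi'_i\colon U_i\lra C$ by
\[
\varphi_1'^{\,*}=(\varphi_1\circ\chi)^*,\qquad\varphi_2'^{\,*}=(\varphi_2\circ\chi)^*-\pi^pt^rz\cdot F^*\partial .
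\]
Both are of Frobenius type, with $\psi=\chi_k$. Let $\delta$ be the vector field on the special fibre of $U_1\cap U_2$ such that $d\chi_k(\delta)=z\,\partial$, and let $\alpha$ be an automorphism with leading term $\pi\delta$. By Remark \ref{lowest},
\[
\alpha\circ\varphi_2'^{\,*}=(\varphi_2\circ\chi)^*+\pi^p(z^p-t^rz)\cdot F^*\partial=\varphi_1'^{\,*}.
\]
Gluing $U_1$ and $U_2$ by $\alpha$, we obtain a curve $\Lambda$ over $R_{p+1}$ and a morphism $\varphi\colon\Lambda\lra C$ of Frobenius type. The rational homomorphism $\tau$ can be computed on $U_1$, where it is equal to $\chi_k^*\sigma_1$. Hence $N=\chi_k^*N_D$ has positive degree.
\end{proof}

\subsection{The lifting theorem}\label{limit}

\begin{proof}[Proof of Theorem \ref{three}]
By Proposition \ref{first} and two applications of Corollary \ref{step}, there is an approximate cover $(\Lambda^{(3)},\varphi^{(3)})$ of level $p+3$. From this level on, case (b) of Proposition \ref{extension} applies. It yields approximate covers $(\Lambda^{(j)},\varphi^{(j)})$ of level $p+j$ for all $j\geq3$, such that the $(j+1)$-th one coincides with the $j$-th one modulo $\pi^j$.

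\medskip
The curves $\Lambda^{(j)}\otimes R_j$ thus define a smooth proper formal curve over $R$, together with a morphism to the completion of $C\otimes_WR$. An ample line bundle on the special fibre lifts to this formal curve. By Grothendieck's existence theorem, the curve and the morphism come from a morphism $\varphi\colon\Lambda\lra C\otimes_WR$ of curves over $R$. Its special fibre $\psi\circ F$ is finite and inseparable. As $\varphi$ is proper, it is finite.
\end{proof}

\section{Construction of surfaces}\label{surfaces}

\subsection{From curves to surfaces}
In this paragraph, no assumption is made on $e$.

\begin{theorem}\label{machine}
Let $\varphi\colon\Lambda\lra C$ be a finite morphism of curves over $R$. Assume that $C$ has genus at least two and that $\varphi_k$ is inseparable. Then there exist a smooth projective surface $Y$ over $R$, admitting a smooth morphism onto a curve, and an ample line bundle $L$ on $Y$ such that $\HH^1(Y_k,L_k^{-1})\neq0$.
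\end{theorem}

\begin{proof}
We may replace $C$ by a connected finite \'etale cover, and $\Lambda$ by a connected component of the fibre product; the differential of $\varphi_k$ remains zero. So we can assume that the genus $g$ of $C$ is at least $p$. By Lemma \ref{tango}, there exist a line bundle $A$ of degree one on $C$ and a nonzero class $\xi$ in $\HH^1(C_k,A_k^{-1})$ killed by $F$. Since $\varphi_k$ factors through the Frobenius morphism of $C_k$, we have $\varphi_k^*\xi=0$.

\medskip
Let $X=\Lambda\times_RC$, let $f\colon X\lra C$ be the second projection, let $\Gamma\subset X$ be the graph of $\varphi$, and put $M=f^*A$. The class $f_k^*\xi$ is nonzero by the K\"unneth formula, and its restriction to $\Gamma_k$ is $\varphi_k^*\xi=0$. Hence
\begin{equation}\label{nonzero}
\HH^1\bigl(X_k,M_k^{-1}(-\Gamma_k)\bigr)\neq0 .
\end{equation}

Fix an integer $m>2g-2$ prime to $p$. We claim that $M^m(\Gamma)$ is ample. If $d$ is the degree of $\varphi$, the intersection numbers on $X_k$ are
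\[
M^2=0,\qquad M\cdot\Gamma=d,\qquad\Gamma^2=-d(2g-2).
\]
So $(mM+\Gamma)\cdot\Gamma>0$ and $(mM+\Gamma)^2>0$. If $Z$ is an irreducible curve distinct from $\Gamma_k$, then $\Gamma\cdot Z\geq0$. Furthermore $M\cdot Z>0$ unless $Z$ is a fibre of $f_k$, in which case $\Gamma\cdot Z=d$. The claim follows from the Nakai--Moishezon criterion on $X_k$.

\medskip
Next we extract an $m$-th root of $\Gamma$, as in \cite{Kodaira67} and \cite{Atiyah}. Let $\Lambda'\lra\Lambda$ and $C'\lra C$ be the maximal connected abelian \'etale covers of exponent $m$. Their degrees are positive powers of $m$. On the special fibres, they induce the zero map on \'etale cohomology with coefficients in $\mathbb{Z}/m$ in degrees one and two. Put $X'=\Lambda'\times_RC'$, and let $\Gamma'$ be the preimage of $\Gamma$ in $X'$. By the K\"unneth formula and proper base change, the map
\[
\HH^2_{\text{\'et}}(X,\mu_m)\lra\HH^2_{\text{\'et}}(X',\mu_m)
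\]
vanishes. The Kummer sequence then gives a line bundle $Q$ on $X'$ such that $Q^m\simeq\cO_{X'}(\Gamma')$. Let
\[
Y=\mathrm{Spec}_{X'}\Bigl(\bigoplus_{i=0}^{m-1}Q^{-i}\Bigr)
\]
be the corresponding cyclic cover branched along $\Gamma'$. The divisor $\Gamma'$ is \'etale over $\Lambda'$, and $m$ is invertible in $R$. Hence $Y$ is smooth over $\Lambda'$, and in particular over $R$. Its geometric fibres over $R$ are connected, since the cover is totally ramified along $\Gamma'$.

\medskip
Let $\rho\colon Y\lra X$ be the composite morphism. It is finite, and $\rho^*\Gamma=mE$ where $E$ is the ramification divisor. We put
\[
L=(\rho^*M)(E).
\]
Then $L^m\simeq\rho^*(M^m(\Gamma))$, so $L$ is ample. The direct image of $\cO_Y(-E)$ on $X'$ is
\[
\cO_{X'}(-\Gamma')\oplus Q^{-1}\oplus\dots\oplus Q^{-(m-1)} .
\]
The cover $X'\lra X$ has degree prime to $p$, so the trace exhibits $\cO_X(-\Gamma)$ as a direct summand of the direct image of $\cO_{X'}(-\Gamma')$. By the projection formula, $M^{-1}(-\Gamma)$ is a direct summand of $\rho_*L^{-1}$. As $\rho$ is finite, the same holds on the special fibres, and \eqref{nonzero} gives $\HH^1(Y_k,L_k^{-1})\neq0$.
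\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{two}]
Apply Theorem \ref{three} to any curve of genus at least two over $W$, and then apply Theorem \ref{machine} to the resulting morphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
(i) $\Rightarrow$ (ii) The group $\HH^0(Y_k,L_k^{-1})$ always vanishes, and $\HH^1(Y_k,L_k^{-1})$ vanishes by Theorem \ref{one}.

\medskip
(ii) $\Rightarrow$ (iii) This is the contrapositive of Theorem \ref{machine}.

\medskip
(iii) $\Rightarrow$ (i) This is the contrapositive of Theorem \ref{three}.
\end{proof}

\begin{remark}
Let $(Y,L)$ be as in Theorem \ref{two}.
\begin{enumerate}
\item[--] By Theorem \ref{DIR}, the surface $Y_k$ does not lift to $W/p^2$. By Theorem \ref{one}, it does not lift, even formally, to any base of ramification index smaller than $p$.
\item[--] Kodaira vanishing on the generic fibre shows that $\HH^1(Y,L^{-1})$ is a torsion module. It is also torsion free, since $\HH^0(Y_k,L_k^{-1})=0$, so it vanishes. Thus $\HH^1(Y_k,L_k^{-1})$ is the $\pi$-torsion of $\HH^2(Y,L^{-1})$.
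\item[--] For $d\geq3$, the scheme $Y\times\mathbb{P}^{d-2}$ with the polarization $L\boxtimes\cO(d-1)$ violates Kodaira vanishing in degree $d-1$ on its special fibre. So counterexamples over $R$ exist in every dimension $d\geq2$ as soon as $e\geq p$.
\end{enumerate}
\end{remark}

\end{document}
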